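\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsthm,enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Md}{\mathsf{M}}

\begin{document}

\title[Non-spherical collapse of gaseous stars]{Non-spherical self-similar collapse of gaseous stars}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study gravitational collapse for the three-dimensional Euler--Poisson system with pressure $p=K\rho^{4/3}$, the only polytropic law that allows self-similar solutions of finite mass. The collapsing stars of Goldreich and Weber are spherically symmetric, as are, to our knowledge, all other collapsing isentropic stars constructed so far. We construct stars without this symmetry. They are classical solutions with a physical vacuum boundary, and their entire mass concentrates at one point in finite time.

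There are two groups of results. The first gives, for every sufficiently large mass, a collapsing star in the shape of a solid torus. It also shows that self-similar collapse is rigid in three ways. It cannot spiral or oscillate, each connected piece of gas exceeds the Chandrasekhar mass $M_*$, and the star is spherical if its total mass is close to $M_*$.

The second group desingularizes total collisions of the $N$-body problem. Every non-degenerate or collinear central configuration gives rise to a family of $N$ separate stars that fall into a common point. Consequently, $NM_*$ is the exact infimum of the masses of $N$-body self-similar collapses, and some collapsing solutions have no symmetry at all.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The implosion of a star under its own weight is modeled, at the Newtonian level, by the Euler--Poisson system with a polytropic pressure law $p=K\rho^\gamma$. The exponent $\gamma=4/3$ is the borderline. Above it, conservation of energy prevents the star from shrinking to a point \cite{DLYY}. At $\gamma=4/3$, Goldreich and Weber \cite{GW} found in 1980 a family of stars that do shrink to a point in finite time, keeping their shape as they go; rigorous treatments are due to Makino \cite{Makino} and to Fu and Lin \cite{FuLin}. The masses of these stars fill a narrow interval that starts at the Chandrasekhar mass $M_*$ and ends, numerically, near $1.045M_*$. For smaller exponents, Guo, Had\v{z}i\'c, and Jang constructed dust-like collapsing stars \cite{GHJdust} and the Larson--Penston solution \cite{GHJLP} and, with Schrecker, the Yahil solutions \cite{GHJS}. Sandine \cite{Sandine} constructed Hunter's solutions. See \cite{Hadzic} for a survey and \cite{LinWu} for a recent account.

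All of these solutions are spherically symmetric, and it is a basic question whether a polytropic star can collapse with any other shape. The non-radial results that we know of do not answer it. Those in \cite{HJL,Parmeshwar} concern expanding stars. The classical collapsing ellipsoids \cite{LMS,Bogoyavlensky} have uniform density, which requires either zero pressure or an entropy that degenerates at the surface. The non-radial implosions in \cite{CGSS} involve no gravity and are perturbations of a radial profile.

For point masses the situation is very different. Since Euler and Lagrange it has been known that bodies released from rest in a \emph{central configuration} fall into their center of mass without changing their relative positions. One would like to replace each point by a small star. This has been done for uniformly rotating configurations by Lichtenstein \cite{Lichtenstein}, McCann \cite{McCann}, Campos, del Pino, and Dolbeault \cite{CdPD}, and Jang and Seok \cite{JangSeok}. Their bodies have a fixed size, however, and so could not follow the points into a collision.

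Chen, Walsh, and Wheeler \cite{CWW} overcame the analogous obstacle for collapsing point vortices. Their idea is to give each core an internal pressure law that lets it shrink at exactly the rate of the whole configuration. The problem then becomes steady in a contracting frame. After each core is magnified to unit size, the implicit function theorem applies at core radius zero, where only the finite-dimensional system remains. We carry this idea over to gravitation. The role of the shrinkable core is played by a star with $\gamma=4/3$, which is in equilibrium at every radius. A new difficulty is that such a star is in equilibrium at only one mass, so its mass cannot be prescribed in the implicit function theorem and has to be recovered afterwards.

\subsection{Governing equations}

In units where $4\pi G=1$, the density $\rho\ge0$ and velocity $u$ satisfy
\begin{equation}\label{EP}
\left\{\begin{aligned}
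\partial_t\rho+\nabla\cdot(\rho u)&=0\\
\rho(\partial_tu+u\cdot\nabla u)+\nabla p&=\rho\nabla(\Gamma*\rho)
\end{aligned}\right.
\qquad\text{in }\R^3,\qquad \Gamma(x):=\frac1{4\pi|x|},
\end{equation}
with $p=\frac14\sigma^{2/3}\rho^{4/3}$. A connected component of $\{\rho>0\}$ will be called a \emph{body}. The number $\sigma>0$ measures the entropy and is constant on each body. Our main interest is the \emph{isentropic} case $\sigma\equiv1$. Allowing different values of $\sigma$ costs nothing and lets us treat arbitrary mass ratios. By a \emph{classical solution} we mean one with $\rho,u\in C^1$ and with the support of $\rho$ bounded, locally uniformly in time.

For a general exponent $\gamma$, the isentropic system is invariant under the scaling that multiplies $(t,x,\rho)$ by $(\tau,\tau^{2-\gamma},\tau^{-2})$. This multiplies the mass by $\tau^{4-3\gamma}$, so self-similar solutions of finite mass can exist only for $\gamma=4/3$.

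We pass to the contracting variable $\xi=x/a(t)$ and set
\begin{equation}\label{ansatz}
\rho(t,x)=\frac1{a^3}\varrho(\xi),\qquad u(t,x)=\frac{\dot a}{a}x,\qquad \ddot a=-\frac1{a^2}.
\end{equation}
The continuity equation then holds identically. In terms of the enthalpy $w:=\sigma^{2/3}\varrho^{1/3}$, the momentum equation becomes the \emph{steady problem}
\begin{equation}\label{profile}
w=\Gamma*\varrho+\tfrac12|\xi|^2-q\qquad\text{on each body},
\end{equation}
where the constant $q$ may depend on the body. A continuous, compactly supported $\varrho\ge0$ that solves \eqref{profile} and is not identically zero will be called a \emph{profile}. It is \emph{regular} if it has finitely many bodies, these have disjoint closures and $C^4$ boundaries, and $w$ is $C^4$ up to the boundary with negative outward normal derivative. The last property is the physical vacuum condition.

A regular profile belongs to $C^2(\R^3)$, and \eqref{ansatz} turns it into a classical solution of \eqref{EP}. The choice $a=(9t^2/2)^{1/3}$, $t<0$, gives an exactly self-similar solution. The choice $a(0)=1$, $\dot a(0)=0$ gives a gas that starts at rest and collapses at time $\pi/\sqrt8$. In both cases $\rho$ converges to a Dirac mass.

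\subsection{Informal statement of results}

We begin with a single body. Its profile need not be spherical, and there is no upper bound on its mass.

\begin{theorem}[Collapsing tori]\label{torus theorem}
For every sufficiently large $M$ there is a regular isentropic profile of mass $M$ whose support is a solid torus of revolution. As $M\to\infty$, the radius of its central circle is
\[
(1+o(1))\Big(\frac{M\log M}{8\pi^2}\Big)^{1/3},
\]
and its cross section is asymptotically a disk, smaller by a factor of order $1/M$.
\end{theorem}

The next theorem describes what cannot happen. In it, $M_*\approx25.4$ is the Chandrasekhar mass in our units, defined in Section~\ref{LE section}.

\begin{theorem}[Rigidity]\label{rigidity theorem}
Consider the isentropic system.
\begin{enumerate}[label=\rm(\alph*)]
\item Let $(\rho,u)$ be a classical solution for $t<0$ with $\rho\not\equiv0$. Suppose that for some $\tau\in(0,1)$ and $O\in\mathrm O(3)$,
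\begin{equation}\label{DSS}
\rho(\tau t,\tau^{2/3}Ox)=\tau^{-2}\rho(t,x),\qquad
(\rho u)(\tau t,\tau^{2/3}Ox)=\tau^{-7/3}O(\rho u)(t,x).
\end{equation}
Then on $\{\rho>0\}$ the solution is given by \eqref{ansatz}, with $a=(9t^2/2)^{1/3}$ and $\varrho$ a profile.
\item Every body of every profile has mass strictly greater than $M_*$.
\item There exists $\eta>0$ such that every profile of mass less than $M_*+\eta$ is spherically symmetric.
\end{enumerate}
\end{theorem}

Hypothesis \eqref{DSS} includes discretely self-similar solutions and solutions that spiral inward like the vortices in \cite{CWW}. Part (a) says that \eqref{profile} accounts for all of them.

Our main result concerns several bodies. A central configuration of point masses $m_1,\dots,m_N$ is a critical point $z=(z_1,\dots,z_N)$ of
\begin{equation}\label{V}
V(z):=\frac12\sum_jm_j|z_j|^2+\sum_{j<k}m_jm_k\Gamma(z_j-z_k).
\end{equation}
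It is called non-degenerate if the kernel of the Hessian comes only from rotations.

\begin{theorem}[$N$ collapsing stars]\label{N theorem}
Let $z^0$ be a central configuration of masses $m_1,\dots,m_N>0$ that is non-degenerate or collinear, and put $\sigma_j:=m_j/M_*$. There exists $\eta>0$ such that, for any choice of $M_j\in(m_j,m_j+\eta)$, there is a regular profile consisting of $N$ nearly spherical bodies with entropies $\sigma_j$ and masses $M_j$. As $(M_1,\dots,M_N)\to(m_1,\dots,m_N)$, these profiles converge weakly to $\sum_jm_j\delta_{z^0_j}$.
\end{theorem}

The isentropic case is $m_1=\dots=m_N=M_*$. Theorem~\ref{precise theorem} gives a more precise statement with asymptotics. It also treats the minimizers of $V$, with no non-degeneracy assumption. Collinear central configurations exist for every $N$, so Theorems~\ref{rigidity theorem} and~\ref{N theorem} together give a sharp criterion.

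\begin{corollary}[Mass threshold]\label{threshold corollary}
For each $N\ge1$ there exists $\eta_N>0$ with the following property. Let $0<M_1,\dots,M_N<M_*+\eta_N$. The isentropic system has a self-similar collapsing solution consisting of $N$ bodies with these masses if and only if $M_j>M_*$ for all $j$. In particular, the infimum of the total mass over self-similar collapses with $N$ bodies is $NM_*$, and it is not attained.
\end{corollary}

Corollary~\ref{tetrahedron corollary} gives isentropic profiles with four bodies and trivial symmetry group.

\begin{remark}
The same profiles produce non-spherical singularities in two other models. The velocity in \eqref{ansatz} has no shear, so it also solves the Navier--Stokes--Poisson system with zero bulk viscosity. And if $\varrho$ is an isentropic profile and $a=(-3t)^{1/3}$, then $\rho=a^{-3}\varrho(x/a)$ solves the critical Patlak--Keller--Segel equation $\partial_t\rho=\nabla\cdot\big(\rho\nabla(\rho^{1/3}-\Gamma*\rho)\big)$. Radial self-similar blowup for that equation was found in \cite{BL}.
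\end{remark}

Our results are limited to $\gamma=4/3$, and we make no claim of stability. We also do not know whether a single isentropic body diffeomorphic to a ball can have a non-spherical profile.

\subsection{Plan of the article}

Section~\ref{prelim section} introduces the Lane--Emden ball and cylinder, which serve as the cores, and inverts the linearized operator at each of them. In Section~\ref{single section} we construct the tori by desingularizing a circle, and then prove the rigidity theorem. Section~\ref{multiple section} treats multiple stars. There we solve for the shapes of the bodies at arbitrary positions, show that the remaining net forces form a gradient field close to $\nabla V$, and finally adjust the radii to obtain the prescribed masses.

\section{Preliminaries}\label{prelim section}

\subsection{Notation}

Let $d\in\{2,3\}$. We write $B_r$ for the ball of radius $r$ about $0\in\R^d$, and set $B:=B_2$ and $X:=C^1(\overline B)$, with a rotation-invariant norm $\|\cdot\|$. For $W\in X$, the function $W_+^3=\max(W,0)^3$ is always extended by zero outside $B$. The fundamental solutions of $-\Delta$ are $\Gamma_3=\Gamma$ and $\Gamma_2=-\frac1{2\pi}\log|y|$. Convolution with $\Gamma_d$ is compact from $C^0(\overline B)$ to $X$, and $W\mapsto\Gamma_d*W_+^3$ is a $C^2$ map of $X$ into itself.

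For densities on $\R^3$ we put
\[
A[\rho]:=\int|\rho|^{4/3},\qquad D[\rho]:=\frac12\int\rho\,(\Gamma*\rho).
\]
By symmetrization, $\int\rho\nabla\Gamma*\rho=0$ and $\int\rho\,x\cdot\nabla\Gamma*\rho=-D[\rho]$. An isentropic profile satisfies $\frac14\nabla\varrho^{4/3}=\varrho(\nabla\Gamma*\varrho+\xi)$. Integrating this against $1$ and against $\xi$ gives
\begin{equation}\label{virial}
\int\varrho\,\xi=0,\qquad D[\varrho]-\tfrac34A[\varrho]=\int\varrho|\xi|^2>0.
\end{equation}

\subsection{The Lane--Emden cores}\label{LE section}

Let $\theta=\theta_d$ be the radial solution of
\[
-\Delta\theta=\theta_+^3\quad\text{in }\R^d,\qquad\theta>0\ \text{ in }B_1,\qquad\theta=0\ \text{ on }\partial B_1.
\]
Its existence and uniqueness are classical, and $\theta'(r)<0$ for $r>0$. Set $\Md_d:=\int\theta_+^3$. The Chandrasekhar mass is $M_*:=\Md_3$. Comparing values outside $B_1$, we see that
\begin{equation}\label{LE}
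\theta_2=\Gamma_2*(\theta_2)_+^3,\qquad\theta_3=\Gamma*(\theta_3)_+^3-c,\qquad c:=\frac{M_*}{4\pi}.
\end{equation}
The functions $\theta^\lambda:=\lambda\theta(\lambda\,\cdot)$ solve the same differential equation. When $d=3$ they all have mass $M_*$, and they satisfy \eqref{LE} with $\lambda c$ in place of $c$.

\begin{remark}\label{regular remark}
If $W$ is close to $\theta$ in $X$, then $\{W>0\}\subset B_{3/2}$ is bounded by a radial graph near $\partial B_1$, on which $\partial_rW<0$. In our constructions the enthalpy, extended by the right side of \eqref{profile}, solves $-\Delta w=\sigma^{-2}w_+^3-3$ near each body. Two applications of Schauder theory show that it is $C^{4+\alpha}$ there. The profiles built from such $W$ are therefore regular.
\end{remark}

\subsection{Linear analysis}

Put $\omega:=3\theta_+^2$ and
\[
Lh:=h-\Gamma_d*(\omega h),\qquad Z:=\theta+y\cdot\nabla\theta.
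\]
Translation and scaling invariance, and the symmetry of the kernel, give
\begin{equation}\label{L facts}
L\partial_i\theta=0,\qquad-\Delta Z=\omega Z,\qquad\int\omega g\,Lh=\int\omega h\,Lg.
\end{equation}
When $d=3$ we also have $LZ=-c$.

\begin{lemma}[Invertibility]\label{linear lemma}
The following maps are isomorphisms.
\begin{enumerate}[label=\rm(\alph*)]
\item For $d=3$, the map $(h,b)\mapsto\big(Lh+b\cdot y,\ \int\omega h\,y\big)$ on $X\times\R^3$.
\item For $d=2$, the map $(h,b,\mu)\mapsto\big(Lh+b\cdot y+\mu,\ \int\omega h\,y,\ \int\omega h\big)$ on $X\times\R^2\times\R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both maps are compact perturbations of the identity, so it is enough to show that they are injective. Take an element of the kernel, with the convention $\mu=0$ if $d=3$. Integrating the first equation against $\omega\partial_i\theta=\partial_i(\theta_+^3)$ and using \eqref{L facts}, we find $\Md_db_i=0$. Thus $h=\Gamma_d*(\omega h)-\mu$. This formula extends $h$ to a solution of $-\Delta h=\omega h$ on $\R^d$. The extension vanishes at infinity if $d=3$. It is bounded if $d=2$, because then $\int\omega h=0$.

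The radial part of $h$ is a solution of the radial equation that is regular at the origin, and so it is a multiple of $Z$. For $r>1$ we have $Z=-c$ if $d=3$, and $Z=-\frac{\Md_2}{2\pi}(1+\log r)$ if $d=2$. In both cases the multiple must be zero.

Next let $f(r)$ be the coefficient in $h$ of a spherical harmonic of degree $\ell\ge1$. Then $f=O(r^\ell)$ at the origin, and $f$ is a multiple of $r^{2-d-\ell}$ for $r>1$. The positive function $g:=-\theta'$ solves the equation for $\ell=1$. It is comparable to $r$ at the origin and is a multiple of $r^{1-d}$ for $r>1$. The quotient $v:=f/g$ satisfies
\[
-(r^{d-1}g^2v')'+\big(\ell(\ell+d-2)-(d-1)\big)r^{d-3}g^2v=0.
\]
We multiply by $v$ and integrate over $(0,\infty)$. The boundary terms vanish, so $v=0$ for $\ell\ge2$ and $v$ is constant for $\ell=1$. Hence $h=\beta\cdot\nabla\theta$ for some $\beta\in\R^d$. Now $0=\int\omega h\,y=-\Md_d\beta$ gives $h=0$, and then $\mu=0$.
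\end{proof}

In (a) we fix the constant $c$ and leave the mass free. This avoids the scaling degeneracy of the exponent $4/3$; a similar device is used for rotating stars in \cite{JangMakino}.

\subsection{The sharp Hardy--Littlewood--Sobolev type inequality}

We will need the variational characterization of $M_*$. It goes back to \cite{LiebOxford}, and a proof including the cases of equality is in \cite[Section 3]{BCL}. In our normalization it reads as follows.

\begin{theorem}\label{HLS}
For all $0\le\rho\in L^1\cap L^{4/3}(\R^3)$,
\[
D[\rho]\le\frac34\Big(\frac{\|\rho\|_{L^1}}{M_*}\Big)^{2/3}A[\rho].
\]
Equality holds exactly for the multiples of translates and dilates of $(\theta_3)_+^3$.
\end{theorem}

\section{Toroidal stars and rigidity}\label{single section}

Throughout this section $\sigma\equiv1$.

\subsection{Proof of Theorem~\ref{torus theorem}}

It suffices to solve
\begin{equation}\label{delta profile}
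w=\Gamma*\varrho+\tfrac\delta2|\xi|^2-q
\end{equation}
on the support, for some $\delta>0$. Indeed, $\lambda^{-3}\varrho(\cdot/\lambda)$ with $\lambda=\delta^{1/3}$ is then a profile of the same mass.

Let $0<\eps\ll1$. We look for an axisymmetric density concentrated near the horizontal circle of radius $1/\eps$. Write the distance to the axis as $R=\eps^{-1}+y_1$, put $\xi_3=y_2$, and let $\varrho=W_+^3(y)$. Here $W\in X$ is even in $y_2$ and close to $\theta_2$. We impose the normalizations
\begin{equation}\label{torus constraints}
\int y_1W_+^3\,dy=0,\qquad\int W_+^3\,dy=\Md_2,
\end{equation}
which make the total mass exactly $2\pi\Md_2/\eps$.

\begin{lemma}[Potential of a thin ring]\label{ring lemma}
Let $\Lambda:=\log(8/\eps)$. If \eqref{torus constraints} holds, then on $B$
\[
\Gamma*\varrho=\Gamma_2*W_+^3+\frac{\Lambda\Md_2}{2\pi}-\frac{\eps\Lambda\Md_2}{4\pi}y_1+\eps\mathcal E_\eps W_+^3.
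\]
The linear operators $\mathcal E_\eps\colon C^0(\overline B)\to X$ are bounded uniformly in $\eps$ and preserve evenness in $y_2$.
\end{lemma}

\begin{proof}
Integrating in the azimuthal angle gives $\Gamma*\varrho=\int_B\mathcal G(y,y')W_+^3(y')\,dy'$, where
\[
\mathcal G=\frac1{2\pi}\sqrt{\frac{R'}R}\int_0^{\pi/2}\frac{d\phi}{\sqrt{s+\sin^2\phi}},\qquad s:=\frac{|y-y'|^2}{4RR'},\qquad R':=\eps^{-1}+y_1'.
\]
The integral equals $(1+s)^{-1/2}K((1+s)^{-1/2})$, with $K$ the complete elliptic integral of the first kind. By the standard expansion of $K$ near $1$ \cite[(19.12.1)]{DLMF}, it has the form
\[
\big(1+s\alpha(s)\big)\log\frac4{\sqrt s}+s\beta(s),
\]
with $\alpha$ and $\beta$ analytic near $0$. Moreover,
\[
\log\frac4{\sqrt s}=\Lambda-\log|y-y'|+\frac12\log\big((1+\eps y_1)(1+\eps y_1')\big),\qquad
\sqrt{\frac{R'}R}=1+\frac\eps2(y_1'-y_1)+O(\eps^2).
\]
The function $\sqrt{R'/R}-1$ is $O(\eps|y-y'|)$ and has gradient $O(\eps)$, and $s=O(\eps^2|y-y'|^2)$. It follows that
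\[
\mathcal G=\Gamma_2(y-y')+\frac\Lambda{2\pi}+\frac{\eps\Lambda}{4\pi}(y_1'-y_1)+\eps E_\eps(y,y'),
\]
where $|E_\eps|+|\nabla_yE_\eps|\le C(1+|\log|y-y'||)$. Let $\mathcal E_\eps$ be the operator with kernel $E_\eps$, and use \eqref{torus constraints}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{torus theorem}]
We have $\frac\delta2|\xi|^2=\frac\delta{2\eps^2}+\frac\delta\eps y_1+\frac\delta2|y|^2$. Replace the unknown $\delta$ by $b\in\R$ through
\[
\delta=\frac{\eps^2\Lambda\Md_2}{4\pi}-\eps b,
\]
and collect all additive constants in an unknown $\mu$. By Lemma~\ref{ring lemma}, equation \eqref{delta profile} follows from \eqref{torus constraints} together with
\begin{equation}\label{torus equation}
W-\Gamma_2*W_+^3+by_1+\mu=\eps\mathcal E_\eps W_+^3+\tfrac\delta2|y|^2\qquad\text{on }\overline B.
\end{equation}
When the right side is replaced by zero, this system has the solution $(W,b,\mu)=(\theta_2,0,0)$. The linearization there is the operator of Lemma~\ref{linear lemma}(b), restricted to the class that is even in $y_2$, and so it is invertible. On bounded sets, the right side of \eqref{torus equation} and its derivative in $(W,b)$ are $O(\eps)$ in $X$. The contraction mapping principle therefore gives, for each small $\eps$, a solution with
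\[
\|W-\theta_2\|+|b|+|\mu|\le C\eps.
\]
In particular $\delta=\eps^2\big(\Lambda\Md_2/4\pi+O(1)\big)$ is positive.

Given a large $M$, take $\eps=2\pi\Md_2/M$ and dilate by $\delta^{1/3}$. By Remark~\ref{regular remark} we obtain a regular profile supported on a solid torus. Its central circle has radius $\delta^{1/3}/\eps$, and its cross section is asymptotically a disk of radius $\delta^{1/3}$. These are the stated asymptotics.
\end{proof}

The approximation of a thin ring by a polytropic cylinder appears, at a formal level, in Ostriker's work on rotating rings \cite{Ostriker}.

\subsection{Proof of Theorem~\ref{rigidity theorem}}

Part (a) is a fluid version of Sundman's inequality from celestial mechanics; see \cite{Wintner}.

\begin{proof}[Proof of Theorem~\ref{rigidity theorem}{\rm(a)}]
The energy $E=\frac12\int\rho|u|^2+\frac34A[\rho]-D[\rho]$ is conserved, while \eqref{DSS} gives $E(\tau t)=\tau^{-2/3}E(t)$. Hence $E=0$. The moment of inertia $I:=\int\rho|x|^2$ then satisfies
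\[
\dot I=2\int\rho\,x\cdot u,\qquad\ddot I=2\int\rho|u|^2+\tfrac32A[\rho]-2D[\rho]=\int\rho|u|^2.
\]
For $J:=I^{3/4}$, the Cauchy--Schwarz inequality yields
\[
\ddot J=\tfrac34I^{-5/4}\bigg(\int\rho|x|^2\int\rho|u|^2-\Big(\int\rho\,x\cdot u\Big)^2\bigg)\ge0.
\]
By \eqref{DSS}, $J(\tau t)=\tau J(t)$. The monotone function $\dot J$ thus satisfies $\dot J(\tau t)=\dot J(t)$ and must be constant. So $J$ is proportional to $|t|$, and the Cauchy--Schwarz inequality is an equality at all times. This means that on $\{\rho>0\}$,
\[
u=\frac{\dot I}{2I}x=\frac{2x}{3t}=\frac{\dot a}ax.
\]
The continuity equation now gives $\rho=a^{-3}\varrho(x/a)$, and the momentum equation gives \eqref{profile}.
\end{proof}

For part (b), the integral identity \eqref{virial} cannot be applied to one body at a time, because the other bodies exert tidal forces on it. Their potential is harmonic on the given body, however. We exploit this with Talenti's level set method \cite{Talenti}.

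\begin{proof}[Proof of Theorem~\ref{rigidity theorem}{\rm(b)}]
Let $\Omega$ be a body. Then $w$ is smooth and positive in $\Omega$, vanishes on $\partial\Omega$, and satisfies $-\Delta w=w^3-3$. For $0<s<\max_\Omega w$, define $\Omega_s:=\Omega\cap\{w>s\}$ and
\[
\tfrac{4\pi}3r(s)^3:=|\Omega_s|,\qquad m(s):=\int_{\Omega_s}w^3.
\]
For almost every $s$, the divergence theorem and the coarea formula give
\[
\int_{\partial\Omega_s}|\nabla w|=m-4\pi r^3,\qquad\int_{\partial\Omega_s}\frac1{|\nabla w|}\le-4\pi r^2r'.
\]
By the isoperimetric and Cauchy--Schwarz inequalities, the product of these two integrals is at least $(4\pi r^2)^2$. Therefore
\begin{equation}\label{level inequality}
4\pi r^2\le-r'(m-4\pi r^3)<-r'm\qquad\text{for almost every }s.
\end{equation}

Let $\varrho^*=\varrho^*(r)$ be the symmetric decreasing rearrangement of $\varrho\mathbf 1_\Omega$, and let $m^*(r):=\int_{B_r}\varrho^*$. Since $w$ is continuous and $\Omega$ is connected, $r(s)$ is strictly decreasing. Hence $\varrho^*$ is continuous, $\varrho^*(r(s))=s^3$, and $m^*(r(s))=m(s)$. Multiplying \eqref{level inequality} by $s^3r$ and integrating, we find
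\[
\tfrac34A[\varrho^*]=\int4\pi r^3s^3\,ds<\int(-r')\,r\,s^3m\,ds\le\int_0^\infty r\varrho^*(r)m^*(r)\,dr=D[\varrho^*].
\]
The second inequality uses only that $r(s)$ is monotone, and the last equality is Newton's theorem. By Theorem~\ref{HLS}, the mass of $\varrho^*$ exceeds $M_*$, and this is the mass of $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rigidity theorem}{\rm(c)}]
Let $\varrho_n$ be profiles whose masses tend to $M_*$. We show that $\varrho_n$ is radial for large $n$. By (b), we may assume that each has a single body. Let $x_n$ be a maximum point of its enthalpy $w_n$, and write $\theta=\theta_3$ and $\eps_n:=\theta(0)/w_n(x_n)$. Since $-\Delta w_n(x_n)\ge0$, we have $w_n(x_n)^3\ge3$, so $\eps_n$ is bounded. Define
\[
\rho_n(y):=\eps_n^3\varrho_n(x_n+\eps_ny),\qquad W_n(y):=\eps_n\big(\Gamma*\varrho_n+\tfrac12|\cdot|^2-q_n\big)(x_n+\eps_ny).
\]
Then $W_n=\Gamma*\rho_n+P_n$, where $P_n$ is $\frac12\eps_n^3|y|^2$ plus an affine function. The density $\rho_n$ equals $W_n^3$ on the component of $\{W_n>0\}$ containing $0$, and it vanishes elsewhere.

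The functions $\rho_n$ are bounded in $L^1\cap L^\infty$, so $\Gamma*\rho_n$ is bounded in $C^1$. Since $W_n(0)=\theta(0)$ and $\nabla W_n(0)=0$, the coefficients of $P_n$ are bounded. Thus the $\rho_n$ are uniformly Lipschitz on compact sets. Along a subsequence they converge locally uniformly to some $\rho_\infty$, which attains its maximum $\theta(0)^3$ at the origin.

Let $f_n:=\rho_n-\rho_\infty$. By the Brezis--Lieb lemma \cite{BrezisLieb},
\[
A[\rho_n]=A[\rho_\infty]+A[f_n]+o(1),\qquad\|f_n\|_{L^1}=M_*-\|\rho_\infty\|_{L^1}+o(1).
\]
Also $D[\rho_n]=D[\rho_\infty]+D[f_n]+o(1)$, because $f_n\rightharpoonup0$ in $L^{4/3}$ and $\Gamma*\rho_\infty\in L^4$. For large $n$ we have $\|f_n\|_{L^1}\le M_*$, so Theorem~\ref{HLS} gives $D[f_n]\le D[|f_n|]\le\frac34A[f_n]$. On the other hand, $D[\rho_n]\ge\frac34A[\rho_n]$ by \eqref{virial} and scaling. Hence $D[\rho_\infty]\ge\frac34A[\rho_\infty]$. By Theorem~\ref{HLS}, $\rho_\infty$ has mass $M_*$ and is an optimizer. The position and value of its maximum force $\rho_\infty=\theta_+^3$, and $\rho_n\to\theta_+^3$ in $L^1$.

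It follows that $\Gamma*\rho_n\to\theta+c$ in $C^1$, and that $W_n=\rho_n^{1/3}\to\theta$ uniformly on $B_{1/2}$. The polynomials $P_n$ therefore converge to $-c$, and $W_n\to\theta$ in $C^1_{\mathrm{loc}}$. By Remark~\ref{regular remark}, $\rho_n$ is supported in $B_{3/2}$ and equals $(W_n)_+^3$ on $B$. The first identity in \eqref{virial} now shows that $x_n/\eps_n\to0$. We may thus replace $x_n$ by $0$ in the definitions of $\rho_n$ and $W_n$, after which
\[
W_n=\Gamma*(W_n)_+^3+\tfrac12\eps_n^3|y|^2-\eps_nq_n,\qquad\int y\,(W_n)_+^3=0,\qquad W_n\to\theta\ \text{ in }X.
\]
For any $O\in\mathrm O(3)$, the function $W_n\circ O$ satisfies the same equations. The difference $h:=W_n\circ O-W_n$ then obeys $\|Lh\|+|\int\omega h\,y|\le o(1)\|h\|$, uniformly in $O$. Lemma~\ref{linear lemma}(a) gives $h=0$ for large $n$. Since the argument applies to every subsequence, the proof is complete.
\end{proof}

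\section{Multiple collapsing stars}\label{multiple section}

In this section $d=3$ and $\theta=\theta_3$. We fix masses $m_j>0$ and set $\sigma_j=m_j/M_*$.

\subsection{Central configurations}

Let $\mathcal P:=\{z\in(\R^3)^N:z_j\ne z_k\text{ for }j\ne k\}$. If $\ddot a=-a^{-2}$, then point masses at the positions $a(t)z_j$ obey Newton's equations exactly when $\nabla V(z)=0$, with $V$ as in \eqref{V}. The function $V$ is invariant under the diagonal action of $\mathrm O(3)$, and its sublevel sets are compact subsets of $\mathcal P$. In particular, it has minimizers.

\begin{definition}[Non-degeneracy]\label{nondegenerate definition}
A critical point $z^0$ of $V$ is \emph{non-degenerate} if the kernel of $\nabla^2V(z^0)$ is
\[
\mathcal S:=\{Sz^0=(Sz^0_1,\dots,Sz^0_N):S\in\R^{3\times3}\text{ skew-symmetric}\}.
\]
\end{definition}

\begin{example}[Collinear configurations]\label{collinear example}
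Restrict $V$ to the convex set of configurations $z_j=s_je_3$ with $s_1<\dots<s_N$. There it has a positive definite Hessian, and so a unique critical point. By symmetry, this is a critical point of $V$ in $\mathcal P$. These are the configurations of Euler and Moulton \cite{Moulton}. A central configuration has its center of mass at the origin, so every collinear one is of this form after a rotation and relabeling.
\end{example}

\begin{example}[Simplices]\label{simplex example}
Let $\bar m$ be the total mass and $\bar z$ the center of mass. Then
\[
V=\frac{\bar m}2|\bar z|^2+\sum_{j<k}m_jm_k\,g(|z_j-z_k|),\qquad g(r):=\frac1{4\pi r}+\frac{r^2}{2\bar m}.
\]
The function $g$ has a non-degenerate minimum at $r^3=\bar m/4\pi$. For $N=2,3,4$, the regular simplex with this side length and with $\bar z=0$ is therefore a minimizer. A vector in the kernel of the Hessian preserves $\bar z$ and all the side lengths to first order, so it is an infinitesimal rotation. Thus the binary, Lagrange's triangle, and the regular tetrahedron are non-degenerate for all masses.
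\end{example}

\subsection{Abstract operator equation}

We give the $j$-th star its own radius parameter $\eps_j$ and make the ansatz
\begin{equation}\label{N ansatz}
\varrho(\xi)=\sum_j\frac{\sigma_j}{\eps_j^3}\,\rho_j\Big(\frac{\xi-z_j}{\eps_j}\Big),\qquad\rho_j:=(W_j)_+^3,\qquad W_j\in X.
\end{equation}
On the $j$-th body, in the variable $y=(\xi-z_j)/\eps_j$, the enthalpy is $\sigma_jW_j/\eps_j$ and the body's own potential is $(\sigma_j/\eps_j)\Gamma*\rho_j$. The remaining terms in \eqref{profile} are
\[
\Psi_j(\xi):=\frac12|\xi|^2+\sum_{k\ne j}\sigma_k\int_B\Gamma(\xi-z_k-\eps_ky')\rho_k(y')\,dy'.
\]
We choose $q_j=c\sigma_j/\eps_j$, introduce auxiliary unknowns $b_j\in\R^3$, and study the system
\begin{equation}\label{system}
W_j-\Gamma*\rho_j+c+b_j\cdot y=\frac{\eps_j}{\sigma_j}\Psi_j(z_j+\eps_jy)\quad\text{on }\overline B,\qquad\int y\,\rho_j\,dy=0,
\end{equation}
for $j=1,\dots,N$. It makes sense for all small $\eps=(\eps_1,\dots,\eps_N)\in\R^N$. Suppose that the $\eps_j$ are positive, the $W_j$ are close to $\theta$, and all the $b_j$ vanish. Then \eqref{N ansatz} is a regular profile, and $z_j$ is the center of mass of its $j$-th body.

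Fix an open, $\mathrm O(3)$-invariant set $\mathcal U$ with compact closure in $\mathcal P$.

\begin{lemma}[Reduction]\label{reduction lemma}
For $z\in\mathcal U$ and $|\eps|$ small, \eqref{system} has a unique solution $(W_j,b_j)_{j=1}^N$ near $(\theta,0)$. It is a $C^1$ function of $(z,\eps)$, and $\|W_j-\theta\|\le C|\eps|$. The forces
\[
F_j(z,\eps):=\sigma_j\int\rho_j(y)\,\nabla\Psi_j(z_j+\eps_jy)\,dy
\]
are $C^1$ in $(z,\eps)$ and satisfy
\begin{equation}\label{force facts}
F(z,\eps)=\nabla V(z)+O(|\eps|),\qquad F(Oz,\eps)=OF(z,\eps),\qquad\sigma_j^2\Big(\int\rho_j\Big)b_j=\eps_j^2F_j,
\end{equation}
for all $O\in\mathrm O(3)$, uniformly in $z\in\mathcal U$.
\end{lemma}

\begin{proof}
The system is $C^2$ in all its arguments, because the sets $z_j+\eps_j\overline B$ stay a fixed distance apart. At $\eps=0$ it decouples, is independent of $z$, and is solved by $(W_j,b_j)=(\theta,0)$. The linearization there consists of $N$ copies of the operator in Lemma~\ref{linear lemma}(a). The implicit function theorem applies uniformly in $z$ and gives the solution.

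At $\eps=0$ we have $F_j=m_j\big(z_j+\sum_{k\ne j}m_k\nabla\Gamma(z_j-z_k)\big)=\nabla_{z_j}V$, which gives the first property. If $(W_j,b_j)$ solves \eqref{system} at $z$, then $(W_j\circ O^{-1},Ob_j)$ solves it at $Oz$, so uniqueness gives the second. For the third, take the gradient of \eqref{system} and integrate against $\rho_j$. Both $\int\rho_j\nabla W_j=\frac14\int\nabla(W_j)_+^4$ and $\int\rho_j\nabla\Gamma*\rho_j$ vanish.
\end{proof}

It remains to solve $F(z,\eps)=0$. Because of rotation invariance, the Jacobian of this equation is singular whenever $N\ge2$. The next lemma supplies the structure needed to deal with this.

\begin{lemma}[Gradient structure]\label{gradient lemma}
If all the $\eps_j$ are positive, there is an $\mathrm O(3)$-invariant function $V_\eps\in C^1(\mathcal U)$ with $\nabla V_\eps=F(\cdot,\eps)$.
\end{lemma}

\begin{proof}
Define
\[
\mathcal W(z,\rho):=\sum_j\frac{\sigma_j}2\int|z_j+\eps_jy|^2\rho_j+\sum_{j<k}\sigma_j\sigma_k\iint\Gamma(z_j+\eps_jy-z_k-\eps_ky')\rho_j(y)\rho_k(y').
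\]
Its partial derivative in $z_j$ is $F_j$, and its variational derivative in $\rho_j$ is $\sigma_j\Psi_j(z_j+\eps_jy)$. With $\rho_j=\rho_j(z,\eps)$ given by Lemma~\ref{reduction lemma}, set
\[
V_\eps(z):=\mathcal W(z,\rho)-\sum_j\frac{\sigma_j^2}{\eps_j}\Big(\tfrac34A[\rho_j]-D[\rho_j]+c\int\rho_j\Big).
\]
This function is invariant, by uniqueness. Differentiate it in a direction $\dot z$, and let $\dot\rho_j=3(W_j)_+^2\dot W_j$ be the corresponding derivative of $\rho_j$. The derivative of $\frac34A[\rho_j]=\frac34\int(W_j)_+^4$ is $\int W_j\dot\rho_j$. Using \eqref{system}, we obtain
\[
\dot V_\eps=F\cdot\dot z-\sum_j\frac{\sigma_j^2}{\eps_j}\int\Big(W_j-\Gamma*\rho_j+c-\frac{\eps_j}{\sigma_j}\Psi_j\Big)\dot\rho_j
=F\cdot\dot z+\sum_j\frac{\sigma_j^2}{\eps_j}\,b_j\cdot\int y\,\dot\rho_j.
\]
The last integrals vanish because $\int y\rho_j=0$ for every $z$.
\end{proof}

\subsection{Proof of Theorem~\ref{N theorem}}

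We can now state the full result. Let $I_*:=\int|y|^2\theta_+^3$.

\begin{theorem}[Desingularization of central configurations]\label{precise theorem}
Let $m_1,\dots,m_N>0$.
\begin{enumerate}[label=\rm(\alph*)]
\item Let $z^0$ be a non-degenerate or collinear central configuration. There exist $\eps_0>0$ and a $C^1$ map $\eps\mapsto z(\eps)$ on $[0,\eps_0)^N$ with $z(0)=z^0$ and $F(z(\eps),\eps)=0$.
\item For every $\kappa\in(0,1)$ there exists $\eps_0>0$ such that, for each $\eps\in(0,\eps_0)^N$, the equation $F(z,\eps)=0$ has a solution with $V(z)<\min V+\kappa$.
\end{enumerate}
In both cases, \eqref{N ansatz} is a regular profile with $N$ bodies whenever all the $\eps_j$ are positive. For some $\lambda_j=1+O(\eps_j)$, the shapes $W_j$ and the masses $M_j=\sigma_j\int\rho_j$ satisfy
\begin{equation}\label{asymptotics}
\|W_j-\theta^{\lambda_j}\|=O(\eps_j^3),\qquad M_j=m_j+\frac{4\pi I_*}{M_*}\eps_j^3+O(\eps_j^4).
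\end{equation}
\end{theorem}

\begin{proof}
We first prove (a), taking $\mathcal U$ to contain $z^0$. Suppose that $z^0$ is non-degenerate, and let $\Pi$ be the orthogonal projection onto $\mathcal S^\perp$. The Hessian of $V$ is invertible on $\mathcal S^\perp$. The implicit function theorem therefore gives a $C^1$ map $v(\eps)\in\mathcal S^\perp$ with $v(0)=0$ and $\Pi F(z^0+v,\eps)=0$. At $z=z^0+v$ we then have $F\in\mathcal S$, so $F=Sz^0$ for a skew-symmetric $S$, which can be chosen with $|S|\le C|F|$. By Lemma~\ref{gradient lemma}, and by continuity if some $\eps_j$ vanish, $F$ is orthogonal to $Sz$. Thus
\[
0=F\cdot Sz=|F|^2+F\cdot Sv\ge(1-C|v|)|F|^2,
\]
and $F=0$ for small $\eps$.

If $z^0$ is collinear, we restrict to configurations on its line. By the equivariance in \eqref{force facts}, each $F_j$ is then parallel to that line. The restricted Hessian is positive definite by Example~\ref{collinear example}, and the implicit function theorem applies directly.

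For (b), take $\mathcal U=\{V<\min V+2\}$. Let $\mathcal O$ be a connected component of $\{V<\min V+\kappa\}$ that contains a minimizer. Its closure is compact and connected, and can be covered by finitely many balls in $\mathcal U$ with connected union. Since $\nabla(V_\eps-V)=O(|\eps|)$, the oscillation of $V_\eps-V$ on $\overline{\mathcal O}$ is less than $\kappa$ for small $\eps$. As $V=\min V+\kappa$ on $\partial\mathcal O$, the minimum of $V_\eps$ over $\overline{\mathcal O}$ is attained in $\mathcal O$. There $F=0$.

In either case, \eqref{force facts} gives $b_j=0$, so we have a regular profile when the $\eps_j$ are positive. We turn to \eqref{asymptotics}. Expanding $F_j=0$ about $z_j$ and using $\int y\rho_j=0$, we find $\nabla\Psi_j(z_j)=O(\eps_j^2)$. Define $\lambda_j$ by $\lambda_jc=c-\eps_j\Psi_j(z_j)/\sigma_j$. Then \eqref{system} becomes
\[
W_j=\Gamma*\rho_j-\lambda_jc+\varphi,\qquad\varphi=\frac{\eps_j^3}{2\sigma_j}\,y\cdot Hy+O(\eps_j^4)\quad\text{in }X,
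\]
where $H:=\nabla^2\Psi_j(z_j)$. The potential of the other bodies is harmonic near $z_j$, so $\operatorname{tr}H=3$.

The difference $h:=W_j-\theta^{\lambda_j}$ is $O(|\eps|)$, and
\[
\rho_j-(\theta^{\lambda_j})_+^3=\omega h+O\big((\eps_j+\|h\|)\|h\|\big)
\]
uniformly on $B$. Hence $Lh-\varphi$ and $\int\omega h\,y$ are both $O((\eps_j+\|h\|)\|h\|)$. Lemma~\ref{linear lemma}(a) gives $\|h\|=O(\eps_j^3)$, and consequently
\[
Lh=\varphi+O(\eps_j^4),\qquad\int\rho_j=M_*+\int\omega h+O(\eps_j^4).
\]
To evaluate the last integral we use $LZ=-c$, the symmetry in \eqref{L facts}, and the identity $\omega Z=\nabla\cdot(y\theta_+^3)$. These give
\[
c\int\omega h=-\int\omega Z\,Lh=\int\theta_+^3\,y\cdot\nabla\varphi+O(\eps_j^4)=\frac{\eps_j^3}{\sigma_j}\,\frac{\operatorname{tr}H}3\,I_*+O(\eps_j^4).
\]
Multiplying by $\sigma_j/c$ yields the formula for $M_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{N theorem}]
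Along the family in Theorem~\ref{precise theorem}(a), the masses are continuous functions of $\eps$. By \eqref{asymptotics}, there exist $\bar\eps\in(0,\eps_0)$ and $C_0>0$ such that
\[
C_0^{-1}\eps_j^3\le M_j(\eps)-m_j\le C_0\eps_j^3\qquad\text{on }[0,\bar\eps]^N.
\]
Put $\eta:=\bar\eps^3/C_0$. Then $M_j=m_j$ on the face $\eps_j=0$, and $M_j\ge m_j+\eta$ on the face $\eps_j=\bar\eps$. By the Poincar\'e--Miranda theorem, every vector of masses in $\prod_j(m_j,m_j+\eta)$ is attained at some $\eps$, necessarily with positive entries. As the masses tend to $(m_1,\dots,m_N)$, the lower bound forces $\eps\to0$. Then $z(\eps)\to z^0$, and \eqref{N ansatz} converges weakly to $\sum_jm_j\delta_{z^0_j}$.
\end{proof}

Corollary~\ref{threshold corollary} follows. Necessity is Theorem~\ref{rigidity theorem}(a) and (b). Sufficiency is Theorem~\ref{N theorem}, applied to the configuration of Example~\ref{collinear example} with all $m_j=M_*$. We finish with an example that has no symmetry.

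\begin{corollary}[Collapse without symmetry]\label{tetrahedron corollary}
There are regular isentropic profiles with four bodies that are invariant under no isometry of $\R^3$ other than the identity.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{N theorem} to the tetrahedron of Example~\ref{simplex example}, with all $m_j=M_*$ and with four distinct masses $M_j$ close to $M_*$. An isometry that preserves the profile maps each body to itself, and so fixes the four centers of mass. These points are affinely independent.
\end{proof}

\end{document}
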